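# Primes as bulk parameters: a continuum of quasimorphisms on Ham(ℂPⁿ) and the non-displaceable almost toric fibres of ℂP²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya, Oh, Ohta and Ono obtain continua of non-displaceable tori by varying the valuation of a bulk class. We vary the valuation of a prime number instead. For every $n\ge2$ this gives a continuum of linearly independent Calabi quasimorphisms on $\mathrm{Ham}(\mathbb{CP}^n)$, where two were known. It also determines exactly which fibres of Vianna's almost toric fibrations of $\mathbb{CP}^2$ are displaceable, for every Markov triple. The first nontrivial case is a conjecture of Tonkonog and Vianna.

## 1. Introduction

Lines in $\mathbb{CP}^n$ have area 1. "Displaceable" means displaceable by a Hamiltonian diffeomorphism.

### 1.1. The problems and previous results

**Quasimorphisms.** Is the space of homogeneous quasimorphisms on $\mathrm{Ham}(\mathbb{CP}^n)$ infinite-dimensional? For $n=1$ it is, by Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith [CGHMSS]. Bulk deformations give the analogous result for $S^2\times S^2$ and certain blow-ups [FOOO2]. For $n\ge2$, Entov and Polterovich [EP1] constructed one quasimorphism. Kawamoto and Shelukhin [KS] found a second by changing the characteristic of the coefficient field; they credit the case $n=2$ also to unpublished work of Khanevsky and Zapolsky. To my knowledge, two is the best previous bound.

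**Almost toric fibres.** A *Vianna fibration* is an almost toric fibration of $\mathbb{CP}^2$ obtained from the moment map by three nodal trades and some nodal slides, with no node at the monotone point [Vi]. Its base diagram is the moment triangle $\Delta$ of $\mathbb{CP}(p_1^2,p_2^2,p_3^2)$, where
$$p_1^2+p_2^2+p_3^2=3p_1p_2p_3 .$$
We put the monotone fibre over $0$. The vertex $Q_k$ of order $p_k^2$ is joined by a cut to a node $N_k$ in the open segment $(0,Q_k)$.

Which fibres are displaceable? Tonkonog and Vianna [TV] pointed to the tori over the segments $(0,N_k)$ as possibly non-displaceable. For the triple $(1,1,2)$ the relevant tori are
$$T_a=\Big\{[\xi]:\ |\xi|=1,\ |\xi_0^2+\xi_1^2+\xi_2^2|=\sqrt{1-a^2},\ \mathrm{Im}(\bar\xi_1\xi_2)=0\Big\}.$$
They conjectured that $T_a$ is non-displaceable for $0<a\le1/3$ [TV, Conjecture 1.1]. They proved that it cannot be displaced from the Clifford torus for $a\le1/9$. They also showed that bulk classes of degree two cannot prove the conjecture. Lou and Zhang [LZ] list it as open in August 2026.

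**The closest work.** Jo and Kang [JK] recently proved that certain circle bundles around smooth divisors of low degree are heavy over $\mathbb Z$. They deduced infinite-dimensional Hofer quasi-flats in $\mathrm{Ham}(\mathbb{CP}^n)$. Their hypersurfaces around the conic contain the tori $T_a$, and combining their theorem with [MSV] should give another proof that $T_a$ is non-displaceable. However, spectral invariants over $\mathbb Z$ are not quasimorphisms on these groups [KS], and in $\mathbb{CP}^2$ their hypothesis allows only the line and the conic.

### 1.2. New results

A homogeneous quasimorphism $\mu$ on $\mathrm{Ham}(\mathbb{CP}^n)$ is *Calabi* if $\mu(\phi_H)=\int_0^1\!\int H\,\omega^n\,dt$ whenever $H$ is supported in a displaceable compact set. For a function $F$ put
$$\zeta(F)=\int F\omega^n-\mu(\phi_F).$$
Following [EP2], a compact set $X$ is *superheavy* for $\mu$ if $\min_XF\le\zeta(F)\le\max_XF$ for all $F$. Since $\mu$ is conjugation invariant, two sets that are superheavy for the same $\mu$ cannot be displaced from each other.

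**Theorem A.** *Let $n\ge2$. For each prime $\ell$ and each real $s>0$ there is a Calabi quasimorphism $\mu_{\ell,s}$ on $\mathrm{Ham}(\mathbb{CP}^n)$. It has defect at most 2 and is 1-Lipschitz in Hofer's metric.*

*Moreover, there are $s_0>0$ and pairwise disjoint Lagrangian tori $L^s\subset\mathbb{CP}^n$, $0<s<s_0$, with $L^s$ superheavy for $\mu_{2,s}$. The $\mu_{2,s}$ with $0<s<s_0$ are linearly independent. In particular, the bounded cohomology $H^2_b(\mathrm{Ham}(\mathbb{CP}^n);\mathbb R)$ has dimension at least the continuum.*

**Theorem B.** *A fibre of a Vianna fibration is non-displaceable if and only if it lies over*
$$Y=\{0\}\cup\bigcup_{k:\ p_k>1}[0,N_k].$$
*Every regular fibre over $Y$ is superheavy for some $\mu_{\ell,s}$ and cannot be displaced from the Clifford torus.*

**Corollary C.** *For $0<a\le1/3$, the torus $T_a$ can be displaced neither from itself nor from the Clifford torus. For $a<1/3$ it is superheavy for $\mu_{2,(1-3a)/6}$.*

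The rigidity statements all come from one criterion. Let $L_0$ be a monotone Lagrangian torus, with a spin structure, in a closed manifold $(M^{2n},\omega)$. Thus $\omega=\kappa\,\mathrm{Mas}$ on $\pi_2(M,L_0)$, where $\mathrm{Mas}$ is the Maslov index and $\kappa>0$. The potential $W=\sum n_\beta z^{\partial\beta}$ counts Maslov 2 discs through a point. It is a function on $\mathrm{Hom}(H_1(L_0),\mathbb C^\times)$.

Let $P\subset H^1(L_0;\mathbb R)=\mathbb R^n$ be a convex open neighbourhood of $0$. Suppose $(P\times\mathbb R^n/\mathbb Z^n,\sum dr_i\wedge d\theta_i)$ is symplectically embedded in $M$, with $L_0$ as the fibre over $0$. Write $L_u$ for the fibre over $u$. A small such $P$ always exists, by Weinstein's theorem.

**Theorem D.** *Let $\rho\in\mathrm{Hom}(H_1(L_0),\mathbb Q^\times)$ be a critical point of $W$. Let $\ell$ be a prime and $s>0$, and suppose that*
$$u:=s\cdot\mathrm{ord}_\ell\circ\rho$$
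*lies in $P$. Then $L_u$ is non-displaceable. If $M=\mathbb{CP}^n$, then $L_u$ is superheavy for $\mu_{\ell,s}$.*

### 1.3. The idea

In [FOOO1, §§4–5], a bulk class of adjustable valuation compensates for a mismatch between disc areas. As that valuation varies, the fibre carrying a critical point sweeps out a segment.

For $T_a$, the potential with area weights is
$$T^{(1-a)/2}z+T^a\frac{(1+w)^2}{z^2w}.$$
Its critical points are $w=1$, $z^3=8\,T^{(3a-1)/2}$. Floer theory needs $z$ to have valuation zero, which normally forces $a=1/3$. But if the number 2 is given valuation $s$, the condition becomes $a=1/3-2s$. This is legitimate because the curve counts are integers, so they still have nonnegative valuation. The prime takes over the role of the bulk parameter.

We also use the quasimorphism argument of [EP1], closed–open maps as in [Al, EP2, FOOO2], and Fukaya's trick [Fu], which was applied to straight paths of tori in [STV]. The $\mathbb Z/8$ coefficients of [TV] and the integer phenomena of [KS, JK] are earlier signs of this arithmetic.

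The analytic input is classical transversality, compactness, gluing and orientation theory [MS, Se, Sh]. No virtual techniques are needed.

## 2. Spectral invariants with valued coefficients

Fix $K=\mathbb Q_\ell$ with the valuation $v=s\cdot\mathrm{ord}_\ell$.

### 2.1. Definition and properties

Let $M$ be closed and spherically monotone. We use Hamiltonian Floer theory over $\mathbb Z$ [MS, Ch. 12; KS, §2]. For nondegenerate $H$, the group $CF_k(H)$ is freely generated by the finitely many capped orbits $x$ of degree $k$. The differential lowers the action
$$\mathcal A_H(x)=\int_0^1H(t,x(t))\,dt-\int_{\rm cap}\omega .$$
The PSS isomorphism identifies $QH_k(M;\mathbb Z)$ with $HF_k(H)$, and the unit $1$ has degree $2n$.

On $CF_k(H)\otimes K$ define the *level*
$$\lambda\Big(\sum a_xx\Big)=\max_x\big(\mathcal A_H(x)-v(a_x)\big).$$
For a nonzero homogeneous class $a\in QH(M;K)$, let $c(a,H)$ be the infimum of $\lambda$ over the cycles representing $\mathrm{PSS}(a)$.

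**Lemma 1.**

1. *For nondegenerate $H$, the number $c(a,H)$ is finite and lies in the countable set $\mathrm{Spec}(H)+s\mathbb Z$.*
2. *$c(a,H)-c(a,H')\le\int_0^1\max(H_t-H'_t)\,dt$. Hence $c$ extends continuously to all Hamiltonians, is monotone, and commutes with adding constants.*
3. *$c(a*b,H\#H')\le c(a,H)+c(b,H')$.*
4. *For mean-zero $H$, the number $c(a,H)$ depends only on the class of its flow in $\widetilde{\mathrm{Ham}}(M)$.*
5. *If $X$ is compact and displaceable, then $|c(1,H)|$ is uniformly bounded over all $H$ supported in $X$.*

*Proof.* (1) Some linear functional vanishes on boundaries and equals 1 on the representing cycles. Each such cycle therefore has a coefficient whose valuation is at most a fixed constant. This bounds its level below. The possible levels lie in finitely many cosets of $s\mathbb Z$, so the infimum is attained.

(2), (3) Since $v(\mathbb Z)\ge0$, a linear or bilinear map with integer coefficients that raises action by at most $C$ also raises level by at most $C$. Apply this to continuation maps and the pair-of-pants product, using their usual action estimates.

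(4) By continuity we may assume that the time-one map is nondegenerate. Along a homotopy of normalized paths with fixed endpoints, the action spectrum is constant. By (1) and (2), $c$ varies continuously in a countable set, so it is constant.

(5) This is Ostrover's argument [Os]. Choose a nondegenerate $G$ whose time-one map displaces $X$. The Hamiltonians $G\#(\tau H)$, $0\le\tau\le1$, are nondegenerate and have the same spectrum as $G$. As in (4), $c(1,G\#H)=c(1,G)$. Hence
$$c(1,H)\le c(1,\bar G)+c(1,G),$$
where a bar denotes the generator of the inverse flow. The lower bound follows from $c(1,0)\le c(1,H)+c(1,\bar H)$. ∎

### 2.2. The quasimorphisms

Let $M=\mathbb{CP}^n$. Then $QH(M;\mathbb Z)=\mathbb Z[h^{\pm1}]$, where $h$ is the hyperplane class and $h^j$ generates degree $2n-2j$. Put $c_j=c(h^j,\cdot)$. Recapping gives $c_{n+1}=c_0-1$.

**Lemma 2.** *If $G$ generates a loop, then $c_j(G)$ equals the ordinary spectral invariant over $\mathbb C$. In particular, $c_1(0)=0$.*

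*Proof.* Perturb $G$ to $G\#\varepsilon f$, with $f$ a perfect Morse function. There are then exactly $n+1$ orbits. So the integral Floer complex has rank one in each even degree and vanishes in odd degrees. Thus $\mathrm{PSS}(h^j)$ is $\pm$ a single capped orbit, and both invariants equal its action. Let $\varepsilon\to0$. ∎

**Lemma 3.** *For $\phi\in\widetilde{\mathrm{Ham}}(\mathbb{CP}^n)$ we have $c_0(\phi^{-1})=-c_n(\phi)$.*

*Proof.* Let $E$ be a finite-dimensional $K$-space with a weighted maximum norm $\|\sum a_ie_i\|=\max e^{-v(a_i)}\|e_i\|$. For a subspace $B$ and a vector $z\notin B$, we claim that
$$\mathrm{dist}(z,B)\cdot\inf\{\|f\|:\ f\in E^*,\ f|_B=0,\ f(z)=1\}=1.\tag{2.1}$$
For $B=0$, take $f$ proportional to a coordinate at which $\|z\|$ is attained. Otherwise choose $0\ne b\in B$, and replace by $b$ a basis vector at which $\|b\|$ is attained. By the ultrametric inequality, the norm is again a weighted maximum norm in the new basis. Pass to $E/Kb$ and induct. This proves (2.1).

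We may assume that $\phi$ is generated by a nondegenerate normalized $H$. The Hamiltonian $-H(-t,\cdot)$ generates $\phi^{-1}$. Its integral complex in degree $2n-k$ is dual to $CF_k(H)$, and dual generators have opposite actions.

By the universal coefficient theorem, its unit generates $\mathrm{Hom}(HF_0(H),\mathbb Z)$. It therefore takes the value $\pm1$ on $\mathrm{PSS}(h^n)$. Apply (2.1) with $E=CF_0(H)\otimes K$, norm $e^\lambda$, $B$ the boundaries, and $z$ a cycle representing $\mathrm{PSS}(h^n)$. The two factors are $e^{c_n(\phi)}$ and $e^{c_0(\phi^{-1})}$. ∎

The triangle inequality and Lemma 2 give $c_0(\phi)-1=c_{n+1}(\phi)\le c_n(\phi)$. By Lemma 3, $c_0(\phi)+c_0(\phi^{-1})\le1$. Therefore
$$c_0(\phi)+c_0(\psi)-1\le c_0(\phi\psi)\le c_0(\phi)+c_0(\psi).$$
It follows that
$$\mu_{\ell,s}(\phi):=-\lim_{k\to\infty}c_0(\phi^k)/k$$
is a homogeneous quasimorphism on $\widetilde{\mathrm{Ham}}$ of defect at most 2.

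By Lemma 2, it agrees on the central subgroup $\pi_1\mathrm{Ham}(\mathbb{CP}^n)$ with the Entov–Polterovich quasimorphism, which vanishes there [EP1]. So it descends to $\mathrm{Ham}(\mathbb{CP}^n)$. Lemma 1(2) and the bi-invariance of Hofer's metric give the Lipschitz bound. Lemma 1(5) gives the Calabi property. Finally, the associated functional satisfies
$$\zeta(F)=\lim_{k\to\infty}c(1,kF)/k,\qquad \zeta(-F)=-\zeta(F).\tag{2.2}$$

## 3. Proof of Theorem D

Put $L=L_u$, and identify $H_1(L)$ with $H_1(L_0)$.

### 3.1. Fukaya's trick along the whole segment

**Lemma 4.** *There are a diffeomorphism $\varphi$ of $M$, equal near $L_0$ to translation by $u$, and an $\omega$-compatible almost complex structure $J_0$ that is also tamed by $\varphi^*\omega$. The form $\omega_0=\varphi_*\omega$ satisfies*
$$\omega(\beta)=\omega_0(\beta)+\langle u,\partial\beta\rangle\qquad\text{for }\beta\in\pi_2(M,L).$$

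*Proof.* Assume $u\ne0$. Choose linear coordinates $r=(r_1,r')$ in which $u=(1,0)$, together with the dual constant coframe $d\theta_i$. For some $\delta>0$, the set $P$ contains $[-\delta,1+\delta]\times\{|r'|\le R\}$. By rescaling $r'$, we can make $R$ as large as we like without changing $\delta$.

Choose $\chi_1:\mathbb R\to[0,1]$, supported in $(-\delta,1+\delta)$ and equal to 1 near 0, with $\chi_1'\ge-1+\varepsilon$ for some $\varepsilon\in(0,1)$. This is possible because $1+\delta>1$. For large $R$, choose $\chi_2:\mathbb R^{n-1}\to[0,1]$, supported in $\{|r'|<R\}$ and equal to 1 near 0, with $|\nabla\chi_2|\le\varepsilon/2$. Set
$$g(r)=r+\chi_1(r_1)\chi_2(r')\,u,\qquad\varphi(r,\theta)=(g(r),\theta).$$
Then $\langle Dg\,X,X\rangle\ge\frac\varepsilon2|X|^2$. In particular $\partial g_1/\partial r_1>0$, so $\varphi$ is a compactly supported diffeomorphism. Extend it by the identity.

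Near its support put $J_0\partial_{r_i}=\partial_{\theta_i}$, and extend $J_0$ compatibly with $\omega$ to $M$. For a nonzero vector $Z=(X,X')$ over the support,
$$\varphi^*\omega(Z,J_0Z)=\langle Dg\,X,X\rangle+\langle Dg\,X',X'\rangle>0 .$$
Finally, $\varphi^*\omega-\omega=d\sum(g_i-r_i)\,d\theta_i$, so Stokes' theorem gives the area formula. ∎

Tameness is an open condition, so we may take $J_0$ generic. Put $J=\varphi_*J_0$. Then:

- $(M,\omega_0,L)$ is isomorphic to $(M,\omega,L_0)$, so it is monotone with potential $W$.
- $\omega_0=\omega$ near $L$.
- $J$ is $\omega_0$-compatible and $\omega$-tame.

In particular, **every nonconstant $J$-holomorphic disc on $L$ has Maslov index at least 2**. Since $u=v\circ\rho$, we also have the key identity
$$\omega(\beta)=\kappa\,\mathrm{Mas}(\beta)+v\big(\rho(\partial\beta)\big).\tag{3.1}$$

### 3.2. A lower bound for spectral invariants

**Proposition 5.** *For every neighbourhood $V$ of $L$ there is a constant $C_V$ such that $c(1,F)\ge-C_V$ for all $F\in C^\infty(M)$ vanishing on $V$. Here $c$ is defined using $\omega$.*

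*Proof.* Shrink $V$ so that $\omega=\omega_0$ on $V$.

**Step 1: the monotone complex.** Form the usual Floer complex $(C,d)$ of $(L,\rho)$ in $(M,\omega_0)$ [Sh, §2]. Use a small Hamiltonian $G$, supported in $V$, that near $L$ is the pullback of a Morse function on $L$. Its chords $y$ are constant and have degrees $|y|\in\{0,\dots,n\}$. Each strip is weighted by the value of $\rho$ on its boundary loop.

The unit $e\in C$ counts rigid solutions on the disc $S_0$ with one boundary puncture, weighted in the same way. Choose its Hamiltonian perturbation 1-form $\mathcal K$ to take values in functions supported in $V$, and to vanish near the centre of $S_0$. This suffices for transversality, since every solution has boundary on $L$. Solutions in class $\beta$ with output $y$ have index $\mathrm{Mas}(\beta)+|y|$.

Take all domain-dependent almost complex structures equal to $J$ along the boundary, and so close to $J$ that $\omega$ tames them. The Hamiltonian vector fields are the same for both symplectic forms. So these equations are also Floer equations for $\omega$.

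By monotonicity, $d$ and $e$ are finite sums with rational coefficients. A monotone torus has nonzero Floer cohomology over $\mathbb C$ at every critical point of its potential [BC, §3.3; Sh, §4]. Hence the unit is not exact, and there is a rational linear functional $\eta$ on $C$ with
$$\eta\circ d=0,\qquad\eta(e)=1.$$
Extend scalars to $K$. None of these choices depends on $F$.

**Step 2: closed–open solutions.** From now on we use $\omega$. Choose a nondegenerate $H$ with $\|H-F\|_{C^0}\le1$. Let $S$ be $S_0$ minus its centre, with an incoming cylindrical end there. Choose a closed 1-form $\alpha$ on $S$ that equals $dt$ on the cylindrical end and vanishes on the strip-like end.

Consider the Floer equation on $S$ with boundary on $L$ and perturbation form
$$\mathcal K+F\alpha+\chi\,(H-F)\,dt,$$
where $\chi$ is a monotone cutoff on the cylindrical end, equal to 1 near the puncture. This form is admissible along the boundary because $F|_L=0$. Use $\omega$-tame almost complex structures that equal $J$ on $\partial S$ and match the Floer data on the ends. A small generic perturbation makes all solutions regular.

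The function $F$ vanishes on the support of $\mathcal K$, and $d\alpha=0$. Thus the curvature consists of the curvature of $\mathcal K$, the term $\chi'(H-F)$, and the small perturbation. Its contribution to the energy is bounded independently of $F$ and $H$.

A solution with input the capped orbit $x$ and output $y$, together with the cap of $x$, defines a class $\beta\in\pi_2(M,L)$. Its index is
$$\mathrm{Mas}(\beta)+|y|+\deg x-2n.\tag{3.2}$$
The energy identity gives
$$0\le\text{energy}\le\omega(\beta)+\mathcal A_H(x)+C_1,\tag{3.3}$$
with $C_1$ independent of $F$ and $H$.

**Step 3: compactness.** Under a bound on $\omega(\beta)$, Gromov–Floer compactness applies. Disc bubbles are $J$-holomorphic, so they have Maslov index at least 2. Sphere bubbles have Chern number at least 1. Each bubble therefore uses up at least 2 of the index.

The component on $S$ and all Floer strips and cylinders are regular, so their indices are nonnegative. Hence no bubbling occurs in moduli spaces of dimension at most one. Under an area bound, the zero-dimensional spaces are finite, and the one-dimensional spaces are compactified by once-broken solutions.

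**Step 4: an $\ell$-adically convergent chain map.** Define
$$\Phi(x)=\sum_{\text{rigid solutions}}\pm\,\rho(\partial\beta)\,y .$$
For fixed $x$ and $y$, formula (3.2) fixes $\mathrm{Mas}(\beta)$. By (3.1), $v(\rho(\partial\beta))$ then equals $\omega(\beta)$ plus a constant. By Step 3, only finitely many terms have valuation below any given bound. So the series converges in $K=\mathbb Q_\ell$.

The ends of the one-dimensional spaces cancel class by class, and the weights multiply under gluing. Therefore $\Phi\partial=\pm d\Phi$.

The cycle $\mathrm{PSS}(1)$ counts rigid perturbed planes. Glue the plane to $S$. Then deform the resulting data on $S_0$ to the data defining $e$, keeping the almost complex structures $\omega$-tame and equal to $J$ on the boundary.

The index argument of Step 3 also excludes bubbling in the parametrized moduli spaces of dimension at most one. Their rigid elements satisfy $\mathrm{Mas}(\beta)+|y|=-1$, so their weighted count converges by (3.1). Counting the ends of the one-dimensional spaces gives
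$$\Phi(\mathrm{PSS}(1))-e\in\operatorname{im}d.\tag{3.4}$$

**Step 5: the estimate.** Let $z=\sum a_xx$ be any cycle over $K$ representing $\mathrm{PSS}(1)$. Here $\deg x=2n$, so rigid solutions have $\mathrm{Mas}(\beta)=-|y|\le0$. By (3.1) and (3.3),
$$v(\rho(\partial\beta))\ge\omega(\beta)\ge-\mathcal A_H(x)-C_1 .$$
Thus every coefficient of $\Phi(z)$ has valuation at least $-\lambda(z)-C_1$.

By (3.4), $\eta(\Phi(z))=1$. Taking valuations gives
$$0\ge-\lambda(z)-C_1+\min_yv(\eta(y)).$$
This bounds $c(1,H)$ below independently of $F$. Since $|c(1,H)-c(1,F)|\le1$, the proposition follows. ∎

### 3.3. Conclusion of the proof

Suppose $L$ is displaceable. Choose $F$ with displaceable support and $F=1$ on a neighbourhood $V$ of $L$. Proposition 5 gives
$$c(1,kF)=k+c(1,k(F-1))\ge k-C_V$$
for all $k$. This contradicts Lemma 1(5).

Now let $M=\mathbb{CP}^n$ and let $F$ be arbitrary. Given $\varepsilon>0$, choose $F'\le F$ that equals the constant $\min_LF-\varepsilon$ near $L$. Proposition 5 and (2.2) give
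$$\zeta(F)\ge\zeta(F')\ge\min_LF-\varepsilon .$$
So $\zeta(F)\ge\min_LF$. Applying this to $-F$ gives $\zeta(F)\le\max_LF$. This proves Theorem D. ∎

The Clifford torus has potential $z_1+\dots+z_n+(z_1\cdots z_n)^{-1}$, with critical point $(1,\dots,1)$. By Theorem D with $u=0$, **the Clifford torus is superheavy for every $\mu_{\ell,s}$**.

## 4. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* The quasimorphisms were constructed in §2.2.

Pascaleff and Tonkonog [PT] construct a monotone torus in $\mathbb{CP}^n$ with potential
$$W=z_2+\dots+z_n+R,\qquad R=\frac{(z_1+z_2)^2}{z_2^2\,z_1z_2\cdots z_n}.$$
This is the case $k=2$ of their family, with $z_i=x_i^{-1}$. The logarithmic derivatives of $W$ are
$$R\Big(\frac{2z_1}{z_1+z_2}-1\Big),\qquad z_2+R\Big(\frac{2z_2}{z_1+z_2}-3\Big),\qquad z_i-R\quad(i\ge3).$$
They all vanish at $\rho=(2,2,1,\dots,1)$, where $R=1$.

By Theorem D, the torus $L^s:=L_{(s,s,0,\dots,0)}$ is superheavy for $\mu_{2,s}$ for all small $s>0$. These tori are pairwise disjoint.

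Given distinct small $s_1,\dots,s_m$, choose mean-zero functions $F_i$ with $F_i=\delta_{ij}$ on $L^{s_j}$. Then $\mu_{2,s_j}(\phi_{F_i})=-\delta_{ij}$, which proves linear independence. By Banyaga's theorem $\mathrm{Ham}(\mathbb{CP}^n)$ is perfect, so its homogeneous quasimorphisms inject into $H_b^2$. ∎

*Proof of Corollary C.* We use the description in [Wu] and [TV, §3]. The tori $T_a$ are fibres of a toric structure on $\mathbb{CP}^2\setminus\mathbb{RP}^2$, whose moment image is a triangle minus a vertex. The monotone fibre $T_{1/3}$ has potential
$$z+\frac{(1+w)^2}{z^2w}.$$
On $T_a$, the disc class giving the term $z$ has area $(1-a)/2$, and the other three classes have area $a$. Hence $T_a=L_u$ with $u=((1-3a)/6,\,0)$.

Apply Theorem D to the critical point $(z,w)=(2,1)$, with $P$ the open triangle. For $a<1/3$ take $\ell=2$ and $s=(1-3a)/6$. For $a=1/3$ take $\ell=3$. In both cases $T_a$ and the Clifford torus are superheavy for the same quasimorphism. ∎

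## 5. Proof of Theorem B

Let $W$ be the potential of the monotone fibre $L_0$ of a Vianna fibration. Let $m_k\in H^1(L_0;\mathbb Z)$ be the primitive vector pointing towards $Q_k$. For a number $A\neq 0$ and $m\in H^1(L_0;\mathbb Z)$, write $A^m$ for the local system $\nu\mapsto A^{\langle m,\nu\rangle}$.

We use three known results.

**(V)** [Vi] The Newton polygon of $W$ is the triangle spanned by the primitive inward normals of $\Delta$. In our normalization, $\Delta=\{h_W\ge-1/3\}$, where $h_W(u)$ is the minimum of $\langle u,\nu\rangle$ over the exponents $\nu$ of $W$. Sliding $N_k$ through $0$ replaces $p_k$ by $p_k'=3p_ip_j-p_k$, where $\{i,j,k\}=\{1,2,3\}$.

**(W)** [PT] After this slide, the potential is, up to an integral change of basis,
$$W'=W\circ\Psi,\qquad\Psi(z)=z\cdot(1+z^\gamma)^{m_k},$$
where $\gamma$ is primitive and $\langle m_k,\gamma\rangle=0$. The sign of $m_k$ here is forced by (V). With the other sign, the unique monomial of $W$ maximizing $\langle m_k,\cdot\rangle$ would acquire a pole that nothing cancels.

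**(S)** [Sy, §6; Ev, Ch. 8; GV, §7] A nodal slide is realized by a symplectomorphism that preserves fibres outside the preimage of an arbitrarily small neighbourhood of the sliding segment. A nodal trade is likewise local near its cut.

The link between (W) and cluster algebras goes back to Galkin, Usnich and Cruz Morales; see [PT]. We use it to factor a critical point.

**Proposition 6.** *The potential $W$ has a critical point*
$$\rho=A_1^{m_1}A_2^{m_2}A_3^{m_3},$$
*where the $A_k$ are pairwise coprime positive integers, and $A_k=1$ if and only if $p_k=1$.*

*Proof.* By Markov's descent, every triple is reached from $(1,1,1)$ by steps with
$$p_k\le\max(p_i,p_j)<p_k' .$$
We induct along such a sequence. We also show that $p_a\le p_b$ implies $A_a\le A_b$. For the Clifford torus take $A_1=A_2=A_3=1$.

*The new triangle.* For generic $u$, give each monomial $z^\nu$ the valuation $\langle u,\nu\rangle$. The terms $z^\nu(1+z^\gamma)^{\langle m_k,\nu\rangle}$ of $W'$ then have distinct valuations. Therefore
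$$h_{W'}(u)=h_W\big(u+\min(0,\langle u,\gamma\rangle)\,m_k\big),$$
and by continuity this holds for all $u$. By (V), the new triangle is $\tau(\Delta)$, where
$$\tau(u)=u-\min(0,\langle u,\gamma\rangle)\,m_k .$$
Its vertices are $\tau(Q_i)$ and $\tau(Q_j)$, whose orders are unchanged, and a new corner on the ray through $-m_k$.

The vectors $m_i$ and $m_j$ lie strictly on opposite sides of $\mathbb Rm_k$. Order them so that $b=\langle m_i,\gamma\rangle>0$ and $c=-\langle m_j,\gamma\rangle>0$. Then
$$m_i'=m_i,\qquad m_j'=m_j+c\,m_k,\qquad m_k'=-m_k.\tag{5.1}$$

*The new critical point.* We have $\rho^\gamma=A_i^b/A_j^c>0$. Define $A_k'$ by
$$A_kA_k'=A_i^b+A_j^c.\tag{5.2}$$
Then $1+\rho^\gamma=A_kA_k'/A_j^c$. The map $\Psi$ is an automorphism of $\{1+z^\gamma\ne0\}$. So $W'$ has the critical point
$$\Psi^{-1}(\rho)=\rho\cdot(1+\rho^\gamma)^{-m_k}=A_i^{m_i'}A_j^{m_j'}(A_k')^{m_k'}.$$

*Integrality.* Let $B$ be the skew-symmetric matrix of determinants of pairs of the vectors $m_1,m_2,m_3$. Then $|B_{ik}|=b$ and $|B_{kj}|=c$, and these two entries have the same sign. By (5.1),
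$$B'_{ik}=-B_{ik},\qquad B'_{jk}=-B_{jk},\qquad B'_{ij}=B_{ij}+B_{ik}|B_{kj}| .$$
This is matrix mutation, and (5.2) is its exchange relation. A change of basis can only change the overall sign of $B$, which does not affect the exchange relations.

The numbers $A_k$ are therefore the values at $(1,1,1)$ of cluster variables. Cluster variables are Laurent polynomials with integer coefficients [FZ, Theorem 3.1]. Hence $A_k'$ is a positive integer.

*Coprimality.* By (5.2), a prime dividing $A_k'$ and one of $A_i,A_j$ would divide the other as well.

*Growth.* For the Clifford torus, the off-diagonal entries of $B$ are $\pm3$. Mutation preserves divisibility by 3, so $b,c\ge3$. Put $A=\max(A_i,A_j)$. By induction $A_k\le A$, and so
$$A_k'\ge(A^3+1)/A>A\ge1 .$$
This completes the induction. ∎

For example, the triples $(1,1,2)$, $(1,2,5)$ and $(1,5,13)$ give $(A_1,A_2,A_3)=(1,1,2)$, $(1,2,9)$ and $(1,9,365)$. The segment belonging to the Markov number 5 is thus detected by the prime 3.

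**Fibres over $Y$ are non-displaceable.** Suppose $p_k>1$, and choose a prime $\ell$ dividing $A_k$. By coprimality,
$$s\cdot\mathrm{ord}_\ell\circ\rho=s\,\mathrm{ord}_\ell(A_k)\,m_k .$$
Every $u\in(0,N_k)$ has this form for some $s>0$. A thin convex neighbourhood $P$ of $[0,u]$ avoids the cuts and the boundary, so action-angle coordinates exist over it. Theorem D shows that the fibre over $u$ is superheavy for $\mu_{\ell,s}$. For $u=0$, use a prime not dividing $A_1A_2A_3$.

These fibres can therefore be displaced neither from themselves nor from the Clifford torus. The nodal fibre over $N_k$ is non-displaceable as well, since a map displacing it would displace all nearby fibres.

**All other fibres are displaceable.** Let $u\notin Y$. We induct on $p_1+p_2+p_3$.

For $(1,1,1)$, use (S) to shorten the cuts and undo the nodal trades. The fibre over $u$ becomes either a noncentral toric fibre or a subset of the toric preimage of a small neighbourhood of one cut. The cyclic permutation of homogeneous coordinates is Hamiltonian, and it rotates the moment triangle about $0$ with order three. It displaces both kinds of set.

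For any other triple, let $p_k>1$ be the largest entry. Since $u\notin Y$, the segment $[-\varepsilon m_k,N_k]$ misses $u$ for small $\varepsilon>0$. Slide $N_k$ along this segment to $-\varepsilon m_k$, and transfer the cut by $\tau$. The result is a Vianna fibration for a smaller triple. Its set $Y'$ is contained in $\tau(Y)\cup[0,-\varepsilon m_k]$, so $\tau(u)\notin Y'$.

By (S), a symplectomorphism carries the fibre over $u$ to the new fibre over $\tau(u)$. That fibre is displaceable by induction, and symplectomorphisms preserve displaceability. This proves Theorem B. ∎
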